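\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,enumitem,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{subsection}
\numberwithin{thm}{subsection}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{example}[thm]{Example}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\bdry}{\partial}
\newcommand{\op}{\operatorname}
\newcommand{\step}[1]{\vskip.1in\noindent{\em Step #1.}}

\begin{document}

\title{Equivariant nearby Lagrangians and solvable groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a finite group $G$ is solvable if and only if every $G$-invariant closed exact Lagrangian in a cotangent bundle is $G$-homotopy equivalent to the base. For every non-solvable $G$ we construct invariant Lagrangian spheres without fixed points in the cotangent bundles of linear $G$-spheres that have fixed points, and we determine all the $G$-homotopy types that occur over large linear spheres.
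\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}\label{sec: intro}

Several constructions of Floer cohomology are available for Lagrangians that are invariant under a finite group $G$ \cite{KS,SS,CH,HLS}, and that of Bao and Honda \cite{BH} places no restriction on $G$. Much of the interest in these theories lies in what they reveal about fixed points. When $G$ has prime order this is the subject of the localization theorems of \cite{SS,La,BLM}, which are the Floer-theoretic counterpart of Smith theory. These theorems leave open what symplectic topology can say about the fixed points of an arbitrary finite group.

Here we settle this question for closed exact Lagrangians in cotangent bundles. In the absence of a group action, Abouzaid and Kragh \cite{Ab,Kr,AK}, following \cite{FSS,Na}, proved that such a Lagrangian is homotopy equivalent to the base. It need not be Hamiltonian isotopic to the zero section, by the recent counterexample \cite{OAI} to Arnold's nearby Lagrangian conjecture. We show that the theorem of Abouzaid and Kragh holds $G$-equivariantly exactly when $G$ is solvable. For every other group all the fixed points can disappear.

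\vskip.1in
Throughout, $Q$ is a closed connected smooth $G$-manifold, $G$ acts on $T^*Q$ by the cotangent lift, $\lambda$ is the canonical $1$-form, and $\pi:T^*Q\to Q$ is the projection. We call $L\subset T^*Q$ an {\em invariant nearby Lagrangian} if:
\begin{enumerate}[label=\textbf{(N)}]
\item $L$ is a nonempty, closed, embedded, exact Lagrangian submanifold and $g(L)=L$ for all $g\in G$.
\end{enumerate}
Representations are real, orthogonal and finite-dimensional, and $S(V)$ is the unit sphere of $V$. We write $X^H$ for the fixed set of a subgroup $H$. An {\em $H$-Hamiltonian isotopy} is one generated by a compactly supported $H$-invariant Hamiltonian.

Topology alone does not force $L$ to have a fixed point when $Q$ has one, even if $G$ is abelian.

\begin{example}\label{ex: immersed}
The group $G=\Z/30\times\Z/30$ acts smoothly on a disk without fixed points \cite{O1}. Thicken this disk to an invariant disk $D$ of codimension zero in a representation $W$ with $W^G\neq0$. As recalled in Section~\ref{subsec: families}, the hypersurface $\bdry D$ defines an invariant {\em immersed} exact Lagrangian sphere in $T^*S(W)$. It projects to $S(W)$ by a homotopy equivalence and has no fixed point, although $S(W)^G\neq\varnothing$.
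\end{example}

For embedded Lagrangians the answer is as follows.

\begin{thm}[Equivariant nearby Lagrangians]\label{thm: main}
The following conditions on a finite group $G$ are equivalent:
\begin{enumerate}
\item $G$ is solvable.
\item For every $Q$ and every invariant nearby Lagrangian $L\subset T^*Q$, the projection $L\to Q$ is a $G$-homotopy equivalence.
\item For every representation $V$ with $\dim V^G\geq2$, every invariant nearby Lagrangian in $T^*S(V)$ contains a point fixed by $G$.
\end{enumerate}
\end{thm}

We can say exactly which fixed sets may disappear. A {\em family} is a nonempty set $\F$ of subgroups of $G$ that is closed under conjugation and under passing to subgroups. It is {\em separating} if $K\in\F$ whenever $K$ has a normal subgroup of prime index that belongs to $\F$. The solvable subgroups form the smallest separating family. The proper subgroups of a nontrivial perfect group form another. Let $E\F$ be the classifying space of $\F$, that is, a $G$-CW complex whose $H$-fixed set is contractible for $H\in\F$ and empty otherwise. Set
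$$\F(L)=\{H\subset G~|~L^H\neq\varnothing\}.$$

\begin{thm}[Classification]\label{thm: classification}
Let $G$ be any finite group.
\begin{enumerate}
\item Suppose that $Q^H$ is nonempty and connected for all $H\subset G$, and let $L\subset T^*Q$ be an invariant nearby Lagrangian. Then $\F(L)$ is a separating family and $L$ is $G$-homotopy equivalent to $Q\times E\F(L)$.
\item There is an integer $k=k(G)$ with the following property. If $V$ contains $k$ copies of the regular representation and $\F$ is a separating family, then $T^*S(V)$ contains an invariant nearby Lagrangian $L$ with $\F(L)=\F$.
\item The Lagrangian in (2) can be chosen so that, for every $H\in\F$, it is $H$-diffeomorphic to $S(V)$ and $L\times S^1\subset T^*(S(V)\times S^1)$ is $H$-Hamiltonian isotopic to the zero section. Here $G$ acts trivially on $S^1$.
\end{enumerate}
\end{thm}

Thus, over a large linear sphere, the $G$-homotopy types of invariant nearby Lagrangians are in bijection with the separating families. Taking $\F$ to be the family of proper subgroups gives:

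\begin{cor}\label{cor: perfect}
Let $G$ be a nontrivial perfect group, for example $A_5$. There are a closed $G$-manifold $Q$ with $Q^G\neq\varnothing$ and an invariant nearby Lagrangian in $T^*Q$ which is $H$-Hamiltonian isotopic to the zero section for every proper subgroup $H$, but which has no point fixed by $G$.
\end{cor}

No invariant of $H$-Hamiltonian isotopy with $H\neq G$ distinguishes this Lagrangian from the zero section. This applies in particular to the equivariant Floer cohomology of all the $p$-subgroups of $G$. The same phenomenon occurs in closed monotone symplectic manifolds; see Corollary~\ref{cor: closed}.

\vskip.1in
The solvable case is a short induction that alternates Smith theory with the theorem of Abouzaid and Kragh. The substance of the paper is the construction for non-solvable groups, and two of its ingredients are borrowed. The first is Oliver's action on a disk \cite{O2}, which yields an immersed Lagrangian as in Example~\ref{ex: immersed}. The second is a method for removing double points: if a family of Legendrians is multiplied by $e^f$, where $f$ is a steep function of the parameter, then double points survive only near the critical points of $f$. This is the usual way to turn a Legendrian isotopy into a Lagrangian concordance \cite{EG,Ch}. It is the mechanism behind the counterexample in \cite{OAI}, where the critical points of $f$ are placed at parameters for which the Legendrian is standard.

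That placement is impossible here. An invariant $f$ has a critical point on the fixed locus, and this is precisely where our Legendrians must be nonstandard. The new idea is to make this critical point degenerate, in such a way that no small $G$-invariant perturbation removes it, while a small $H$-invariant perturbation does for each $H\in\F$. The stabilizer of each double point lies in $\F$. We can therefore remove the critical point on the sheets through one double point at a time.

Section~\ref{sec: rigidity} treats the solvable case and Theorem~\ref{thm: classification}(1). Section~\ref{sec: balls} prepares the topological input, including the degenerate critical point. The Lagrangian is constructed in Section~\ref{sec: construction}. The isotopies are given in Section~\ref{sec: isotopies}, where the proofs of the theorems are completed.

\section{Fixed loci of invariant Lagrangians}\label{sec: rigidity}

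Compact smooth $G$-manifolds are finite $G$-CW complexes \cite{I2}. We freely use the equivariant Whitehead theorem: a $G$-map of $G$-CW complexes is a $G$-homotopy equivalence if it is a homotopy equivalence on the fixed set of every subgroup.

\subsection{A single fixed locus}

The only input from Floer theory is the following theorem; see \cite{Ab}, \cite[Corollary 1.2 and Theorem E.2]{Kr} and \cite[Theorem 1]{AK}.

\begin{thm}[Abouzaid, Kragh]\label{thm: AK}
A nonempty closed embedded exact Lagrangian in the cotangent bundle of a closed connected manifold is connected, and its projection to the base is a homotopy equivalence.
\end{thm}

Connectedness holds because each component is Floer-theoretically equivalent to the zero section, so that no two components can be disjoint. For the rest of this section $L\subset T^*Q$ is an invariant nearby Lagrangian.

\begin{lemma}\label{lemma: fixed}
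Let $Q_0$ be a component of $Q^H$. Then $L^H\cap\pi^{-1}(Q_0)$ is either empty or is mapped to $Q_0$ by a homotopy equivalence.
\end{lemma}

\begin{proof}
Restriction of covectors identifies $(T^*Q)^H$ with $T^*(Q^H)$ and preserves the canonical forms. The set $L^H$ is a closed submanifold on which $\lambda$ is exact. At $x\in L^H$ the symplectic form gives an isomorphism $T_x(T^*Q)/T_xL\cong(T_xL)^*$ of representations of $H$. Taking fixed parts shows that $L^H$ has half the dimension of $T^*(Q^H)$ at $x$. So $L^H$ is an exact Lagrangian, and Theorem~\ref{thm: AK} applies.
\end{proof}

\subsection{Extensions of prime index}

\begin{prop}\label{prop: extension}
Let $H$ be a normal subgroup of prime index $p$ in $K\subset G$. If $\pi:L^H\to Q^H$ is a homotopy equivalence, then so is $\pi:L^K\to Q^K$.
\end{prop}

\begin{proof}
The first map is equivariant for $K/H\cong\Z/p$, and the second is its restriction to the fixed sets. By Smith theory \cite[Chapter III]{Br}, applied to the mapping cylinder, the second map is an isomorphism on mod $p$ homology. In particular $L^K$ has a point over every component of $Q^K$. Now apply Lemma~\ref{lemma: fixed}.
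\end{proof}

\begin{cor}\label{cor: solvable}
The map $\pi:L^H\to Q^H$ is a homotopy equivalence for every solvable subgroup $H$. If $G$ is solvable, then $\pi:L\to Q$ is a $G$-homotopy equivalence.
\end{cor}

\begin{proof}
Start from Theorem~\ref{thm: AK} and apply Proposition~\ref{prop: extension} along a composition series of $H$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm: classification}(1)]
Clearly $\F(L)$ is a family. Since $Q^H$ is nonempty and connected, Lemma~\ref{lemma: fixed} shows that $H\in\F(L)$ if and only if $L^H\to Q^H$ is a homotopy equivalence. So $\F(L)$ is separating by Proposition~\ref{prop: extension}. All stabilizers of $L$ belong to $\F(L)$, and hence there is a $G$-map $L\to E\F(L)$. Together with $\pi$ it gives a $G$-map $L\to Q\times E\F(L)$ that is a homotopy equivalence on every fixed set.
\end{proof}

\section{Balls with prescribed stabilizers}\label{sec: balls}

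{\em From now on we fix a separating family $\F$.} A {\em domain} in a representation is a compact submanifold of codimension zero with smooth boundary.

\begin{defn}
An {\em $\F$-ball} in a representation $W$ is a $G$-invariant domain $D\subset W$ such that:
\begin{enumerate}[label=(D\arabic*)]
\item the stabilizer of every point of $D$ belongs to $\F$;
\item for every $H\in\F$ there is a compactly supported $H$-equivariant isotopy $\psi^H_t$, $t\in[0,1]$, of $W$ such that $\psi^H_0=\op{id}$ and $\psi^H_1(D)$ is the unit ball.
\end{enumerate}
\end{defn}

\subsection{Results from equivariant topology}

We need three known results. The first is from \cite{O2}; see also \cite[Section 5.11]{tD}.

\begin{thm}[Oliver]\label{thm: Oliver}
There is a smooth action of $G$ on a closed disk $\Delta$ such that $\Delta^H$ is contractible for $H\in\F$ and empty for $H\notin\F$.
\end{thm}

The second is the theory of equivariant Whitehead torsion for a finite group $H$ \cite{I1,Lu}. It applies to compact smooth $H$-manifolds through their equivariant triangulations \cite{I2}. For an $H$-contractible finite $H$-CW complex $Y$, let $\tau(Y)\in\op{Wh}_H(\mathrm{pt})$ be the torsion of $Y\to\mathrm{pt}$. It vanishes for the unit ball of a representation. Besides the sum and composition formulas, we use:
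\begin{enumerate}[label=(W\arabic*)]
\item If $X^K$ is nonempty and simply connected for all $K\subset H$, then $\op{Wh}_H(X)\to\op{Wh}_H(\mathrm{pt})$ is an isomorphism.
\item If $Y_1$, $Y_2$ and $Y_1\cap Y_2$ are $H$-contractible subcomplexes of $Y_1\cup Y_2$, then $\tau(Y_1\cup Y_2)=\tau(Y_1)+\tau(Y_2)-\tau(Y_1\cap Y_2)$.
\item If $Y_1$ and $Y_2$ are $H$-contractible, then $\tau(Y_1\times Y_2)=\tau(Y_1)+\tau(Y_2)$.
\end{enumerate}
Here (W1) follows from the splitting of $\op{Wh}_H(X)$ into ordinary Whitehead groups, and (W2) is a case of the sum formula. For (W3), the product formula says that $Y_1\times Y_2\to Y_2$ contributes $\tau(Y_1)$ multiplied by the Euler characteristic of $Y_2$ in the Burnside ring of $H$, and this Euler characteristic is $1$.

The third is the following special case of the equivariant $s$-cobordism theorem \cite{ArK}.

\begin{thm}[Araki--Kawakubo]\label{thm: s-cob}
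Let $(\mathcal C;X_0,X_1)$ be a compact smooth $H$-cobordism such that both inclusions $X_i\to\mathcal C$ are $H$-homotopy equivalences and $X_0\to\mathcal C$ has zero torsion. Suppose that every $\mathcal C^K$ is connected of dimension at least $6$, and that $\dim\mathcal C^K-\dim\mathcal C^{K'}\geq3$ whenever $K\subsetneq K'\subset H$. Then $\mathcal C$ is $H$-diffeomorphic to $X_0\times[0,1]$ relative to $X_0$.
\end{thm}

\subsection{Existence of $\F$-balls}

\begin{prop}\label{prop: ball}
There is a representation $W_*$ with $W_*^G\neq0$ such that every representation containing $W_*$ contains an $\F$-ball.
\end{prop}

\begin{proof}
\mbox{}

\step{1} Embed the disk $\Delta$ of Theorem~\ref{thm: Oliver} equivariantly in a representation $W_0$. Let $N\subset W_0$ be a normal disk bundle of $\Delta$ with its corners rounded. It is an invariant domain, all its stabilizers belong to $\F$, and it is $H$-contractible for every $H\in\F$.

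The torsion $\tau(N)$ may be nonzero, and we kill it by passing to a model for the join of $N$ with itself. Let $B_0\subset W_0$ be a round ball centered at the origin that contains $N$ in its interior. Let $N'$ be obtained by equivariantly rounding the corners of
$$(N\times B_0)\cup(B_0\times N)\subset W_0\oplus W_0.$$
Rounding changes this set by a collar, so it does not affect the simple homotopy type. All stabilizers of $N'$ belong to $\F$. For $H\in\F$ the two pieces and their intersection $N\times N$ are $H$-contractible. Hence $N'$ is $H$-contractible, and (W2) and (W3) give
$$\tau(N')=\tau(N)+\tau(N)-2\tau(N)=0.$$

Put $W_*=W_0\oplus W_0\oplus\R[G]^6$. Any $W\supset W_*$ has the form $W_0\oplus W_0\oplus W_1$ with $W_1\supset\R[G]^6$. Let $B_1$ be the unit ball of $W_1$, and let $D$ be $N'\times B_1$ with its corners rounded. Then (D1) holds. For $H\in\F$, the domain $D$ is $H$-contractible and $\tau(D)=0$.

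\step{2} Fix $H\in\F$ and a small round ball $B_x\subset\op{int}D$ centered at a point $x$ fixed by $H$. Put $\mathcal C=D-\op{int}B_x$. We check that Theorem~\ref{thm: s-cob} applies to $(\mathcal C;\bdry B_x,\bdry D)$.

For $K\subset H$, the manifold $D^K$ is homeomorphic to the product of the compact contractible manifold $(N')^K$ with a disk of dimension at least $6$. So $D^K$ is contractible and has simply connected boundary. By excision and duality, $\mathcal C^K$ is a simply connected $h$-cobordism. Hence both boundary inclusions of $\mathcal C$ are $H$-homotopy equivalences. The dimension conditions hold because $\dim\mathcal C^K=\dim W^K$ and $W\supset\R[G]^6$.

By the sum and composition formulas, the torsion of $\bdry B_x\to\mathcal C$ has image $\pm(\tau(D)-\tau(B_x))=0$ in $\op{Wh}_H(\mathrm{pt})$. It therefore vanishes by (W1).

Thus $\mathcal C$ is an equivariant product. Its slices give an $H$-equivariant isotopy from $\bdry D$ to $\bdry B_x$, which we continue to the unit sphere by a translation and a dilation. Equivariant isotopy extension \cite[Chapter VI]{Br} gives (D2).
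\end{proof}

\subsection{Chords}

Let $\nu$ be the outward unit normal of the boundary of a domain $D$. A {\em chord} of $\bdry D$ is a pair of distinct points $m,m'\in\bdry D$ such that
$$\nu(m)=\nu(m')\quad\text{and}\quad m-m'\in\R\,\nu(m).$$

\begin{lemma}\label{lemma: chords}
After a small $G$-equivariant isotopy, the boundary of a $G$-invariant domain $D\subset W$ has only finitely many chords.
\end{lemma}

\begin{proof}
Fix a large closed ball centered at the origin. On this ball, approximate an invariant defining function of $D$ in $C^1$ by a polynomial, and average over $G$ to obtain an invariant polynomial $P_0$. Let $\mathcal P$ be the space of invariant polynomials of degree at most $\max(\deg P_0,4|G|)$. For $P\in\mathcal P$ near $P_0$, the part $D_P$ of $\{P\leq0\}$ in the ball is a domain that is $G$-isotopic to $D$.

Let $(m,m')$ be a chord of $\bdry D_P$. An element that fixes one endpoint fixes the common normal, and so fixes the other endpoint. Hence $m$ and $m'$ have the same stabilizer $H$. They lie in different orbits, because the invariant function $m\mapsto\langle m,\nu(m)\rangle$ takes different values at them. Thus $(m,m')$ belongs to the open semialgebraic subset $\Omega_H\subset W^H\times W^H$ of pairs of points that have stabilizer $H$ and lie in different orbits.

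Put $n=\dim W^H$. Polynomials of degree at most $4|G|$ realize arbitrary $1$-jets at $2|G|$ distinct points. By interpolating and averaging, we see that for $(m,m')\in\Omega_H$ the linear map
$$\mathcal P\to(\R\oplus W^H)^2,\qquad P\mapsto\big(P(m),\nabla P(m),P(m'),\nabla P(m')\big)$$
is onto. The conditions
$$P(m)=P(m')=0,\qquad\nabla P(m),\,\nabla P(m')\in\R\,(m-m')$$
therefore define a subspace of $\mathcal P$ of codimension $2+2(n-1)=2n$. So the semialgebraic set of triples $(P,m,m')\in\mathcal P\times\Omega_H$ that satisfy them has dimension at most $\dim\mathcal P$. For $P$ outside a semialgebraic subset of $\mathcal P$ of smaller dimension, its fiber over $P$ has dimension at most zero and is thus finite \cite{BCR}. Choose $P$ near $P_0$ with this property for all $H$.
\end{proof}

\subsection{A removable critical point}\label{subsec: removable}

Let $D'$ be an $\F$-ball in a representation $W'$ and put $U=W'\oplus\R$. Let $y_0:S(U)\to\R$ be the last coordinate. Stereographic projection identifies $W'\cup\{\infty\}$ equivariantly with $S(U)$, and takes the unit ball to the hemisphere $\{y_0\leq0\}$. Choose a smooth invariant function $u:S(U)\to\R$ that has $0$ as a regular value and satisfies $\{u\leq0\}=D'$. In polar coordinates $b=ry$, with $r\geq0$ and $y\in S(U)$, define
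\begin{equation}\label{eqn: h}
h(ry)=e^{-1/r^2}u(y),\qquad h(0)=0.
\end{equation}
This is a smooth invariant function on $U$ whose only critical point is the origin.

If $G\notin\F$, then $h|_{U^G}$ has a strict minimum at the origin, and every small $G$-invariant perturbation of $h$ still has a critical point. For the subgroups in $\F$ the situation is different.

\begin{lemma}\label{lemma: removable}
For $H\in\F$ and all small $\varepsilon>0$ there is a smooth $H$-invariant function $h^H_\varepsilon$ on $U$ that has no critical points and agrees with $h$ on $\{r\geq\varepsilon\}$. These functions can be chosen so that $h^H_\varepsilon\to h$ in $C^\infty$ as $\varepsilon\to0$.
\end{lemma}

\begin{proof}
There is a smooth path $u_t$, $t\in[0,1]$, of $H$-invariant functions on $S(U)$, each having $0$ as a regular value, with $u_0=y_0$ and $u_1=u$. Indeed, (D2) deforms $u$ to a defining function of the hemisphere, and any two defining functions of a domain are joined by a line segment of defining functions. By compactness there is $c>0$ such that $|u_t(y)|\geq c$ whenever $du_t(y)=0$.

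Let $\theta:\R\to[0,1]$ be smooth, equal to $0$ on $(-\infty,\frac12]$ and to $1$ on $[1,\infty)$. Put
$$\tilde h(ry)=e^{-1/r^2}u_{\theta(r/\varepsilon)}(y).$$
Suppose that $0<r\leq\varepsilon$ and that the angular derivative of $\tilde h$ vanishes at $ry$. Then, with $t=\theta(r/\varepsilon)$,
$$e^{1/r^2}|\bdry_r\tilde h|=\big|2r^{-3}u_t(y)+\varepsilon^{-1}\theta'(r/\varepsilon)\,\bdry_tu_t(y)\big|\geq2c\,\varepsilon^{-3}-O(\varepsilon^{-1}),$$
which is positive for small $\varepsilon$. So the origin is the only critical point of $\tilde h$.

For $r\leq\varepsilon/2$ we have $\tilde h=e^{-1/r^2}y_0$. Let $\zeta(r)$ be a cutoff function that equals $1$ near $0$ and is supported in $[0,\varepsilon/2)$. For $\eta>0$ put
$$h^H_\varepsilon=\tilde h+\eta\,\zeta(r)\,ry_0.$$
This is smooth, since $ry_0$ is a linear function on $U$, and its differential at the origin is nonzero. For $0<r\leq\varepsilon/2$ it equals $R(r)y_0$, where $R(r)=e^{-1/r^2}+\eta r\zeta(r)$. If $\eta$ is small, then $R>0$ and $R'>0$ there. Since $y_0\neq0$ at the critical points of $y_0$, the function $h^H_\varepsilon$ has no critical points.

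On $\{r\leq\varepsilon\}$ the derivatives of order $j$ of both $h$ and $\tilde h$ are $O(r^{-3j}e^{-1/r^2})$, uniformly in $\varepsilon$. Letting $\eta$ tend to zero fast enough with $\varepsilon$ gives the convergence.
\end{proof}

\section{Construction of the Lagrangian}\label{sec: construction}

\subsection{Families of Legendrians}\label{subsec: families}

For a manifold $Z$, let $J^1Z=T^*Z\times\R$ have coordinates $(q,p,z)$ and contact form $dz-\lambda$. Groups act trivially on the coordinate $z$. The projection of a Legendrian embedding to $T^*Z$ is an exact Lagrangian immersion.

A {\em family of Legendrians} over a manifold $B$ is a smooth map $j=(q,p,z):B\times M\to J^1Z$, with $M$ closed, such that each $j_b=j(b,\cdot)$ is a Legendrian embedding. The form $\beta=j^*(dz-\lambda)$ vanishes in the $M$-directions, so we regard $\beta(b,m)$ as an element of $T^*_bB$. The {\em trace} of $j$ is the Legendrian embedding
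$$B\times M\to J^1(B\times Z),\qquad(b,m)\mapsto(b,q;\,\beta,p;\,z).$$
By a {\em double point of the trace over $b$} we mean a pair of distinct points $(b,m)$, $(b,m')$ with the same image in $T^*(B\times Z)$. A {\em chord} of $j_b$ is a pair of distinct points of $M$ at which $(q,p)$ takes the same value. For a smooth function $f:B\to\R$, let $e^fj$ be the family $(q,e^fp,e^fz)$.

\begin{lemma}\label{lemma: rescale}
Suppose that $B$ is compact and carries a Riemannian metric. There is a constant $C$, depending only on $j$, such that the trace of $e^fj$ has no double point over $b$ in each of the following cases:
\begin{enumerate}
\item $j_b$ has no chords;
\item $|df(b)|>C$;
\item $j$ is independent of the parameter near $b$, and $df(b)\neq0$.
\end{enumerate}
The same constant can be used for all $j$ in a smooth compact family.
\end{lemma}

\begin{proof}
The form associated with $e^fj$ is $e^f(\beta+z\,df)$. Hence the double points over $b$ are the chords $(m,m')$ of $j_b$ that satisfy
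\begin{equation}\label{eqn: double}
\beta(b,m)-\beta(b,m')+\big(z(b,m)-z(b,m')\big)\,df(b)=0.
\end{equation}
At a chord the two values of $z$ differ, because $j_b$ is an embedding. This proves (1), and also (3), where $\beta=0$.

By compactness the embeddings $j_b$ are uniformly bi-Lipschitz and the maps $\beta(b,\cdot)$ are uniformly Lipschitz. For a chord, the distance between $j_b(m)$ and $j_b(m')$ in a product metric is $|z(b,m)-z(b,m')|$. So there is a constant $C$ such that $|\beta(b,m)-\beta(b,m')|\leq C|z(b,m)-z(b,m')|$ for all chords. This proves (2) and the last assertion.
\end{proof}

Our Legendrians come from hypersurfaces through the classical hodograph transform. Let $W$ be a representation and $\Sigma=S(W)$, and identify $T^*_v\Sigma$ with $v^\perp\subset W$. If $X:M\to W$ embeds $M$ as the boundary of a domain, with outward unit normal $\nu$, put
$$j_X=\big(\nu,\;X-\langle X,\nu\rangle\nu,\;\langle X,\nu\rangle\big):M\to J^1\Sigma.$$
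This map is Legendrian because $d\langle X,\nu\rangle=\langle X,d\nu\rangle$, and it is an embedding because $X=p+z\nu$ can be recovered from it. Its chords are the chords of the hypersurface $X(M)$. In particular it has no chords if $X(M)$ is a round sphere. Multiplying $X$ by a positive constant multiplies $p$ and $z$ by that constant.

\subsection{The base and the cap}\label{subsec: cap}

Let $W$ and $W'$ be representations that contain $W_*$. Choose $\F$-balls $D\subset W$ and $D'\subset W'$. By Lemma~\ref{lemma: chords} we may assume that $M=\bdry D$ has finitely many chords. Fix isotopies $\psi^H_t$ as in (D2) for $D$. Use $D'$ to define $U=W'\oplus\R$, $u$ and $h$ as in Section~\ref{subsec: removable}.

Put $V=U\oplus W$ and $Q=S(V)$, and let $B$ be the closed unit ball of $U$. Radial projection identifies
$$Q_1=B\times\Sigma\qquad\text{and}\qquad Q_2=S(U)\times\{q\in W~|~|q|<\tfrac43\}$$
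with subsets that cover $Q$. They overlap where $\frac34<|b|\leq1$. There $(b,v)\in Q_1$ corresponds to $(b/|b|,\,v/|b|)\in Q_2$.

Over $Q_1$ our Legendrian will be the trace of a family. Over $Q_2$ it will come from a smoothing of the conormal bundle of $D$, which we now describe. Let $E$ be any of the domains $\psi^H_t(D)$. Choose $\delta\in(0,1)$ such that, for all these $E$, the map $(m,s)\mapsto m+s\nu(m)$ embeds $\bdry E\times[-\delta,0]$ as a collar in $E$. Fix a smooth curve $(r(\sigma),s(\sigma))$, $\sigma\in[-\delta,\infty)$, such that:
\begin{itemize}
\item $r'\geq0$, $s'\geq0$ and $r'+s'>0$;
\item $(r,s)=(0,\sigma)$ near $\sigma=-\delta$;
\item $r\to\infty$, and $s=0$ wherever $r\geq1$.
\end{itemize}
Let $\op{Cap}(E)\subset T^*W=W\times W$ consist of the points $(0,x)$, with $x\in E$ outside the collar, and the points
$$(q,p)=\big(r(\sigma)\nu(m),\;m+s(\sigma)\nu(m)\big),\qquad m\in\bdry E,\quad\sigma\geq-\delta.$$
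It is an embedded submanifold, since $p$ determines $(m,s)$ and $|q|=r$. On the second piece $\langle q,dp\rangle=r\,ds$. Hence the function
$$z=\langle q,p\rangle+\int_\sigma^\infty r\,ds,$$
extended by a constant over the first piece, satisfies $dz=\langle p,dq\rangle$. So $\op{Cap}(E)$ is an exact Lagrangian, and we lift it to $J^1W$ by means of $z$. Its product with the zero section of $J^1S(U)$ restricts to a Legendrian over $Q_2$, which we call the {\em cap of $E$}. The cap has no double points, depends smoothly on $E$, and is invariant under every subgroup that preserves $E$.

For $r=|q|\geq1$ the lift of $\op{Cap}(E)$ is $\{(r\nu(m),\,m,\,r\langle m,\nu(m)\rangle)\}$. Writing $q=rv$, we have $\langle m,dq\rangle=\langle m,v\rangle\,dr+r\langle m,dv\rangle$. Since $r=1/|b|$ on the overlap, this shows:
\begin{enumerate}[label=\textbf{(C)}]
\item Over $Q_1\cap Q_2$, the cap of $E$ coincides with the trace of the family of hypersurfaces $b\mapsto|b|^{-1}\bdry E$.
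\end{enumerate}

\subsection{The scaling function}

\begin{lemma}\label{lemma: phi}
There are a smooth $G$-invariant function $\varphi:B\to\R$ and constants $c_0$ and $\mu>0$ such that:
\begin{enumerate}
\item $\varphi=c_0-\mu h$ on $\{|b|\leq\frac18\}$ and $\varphi=-\log|b|$ on $\{\frac12\leq|b|\leq1\}$;
\item $\varphi$ has finitely many critical points, and those other than the origin lie in $\{\frac18<|b|<\frac14\}$ and have stabilizers in $\F$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $c(r)$ be smooth and nonincreasing, equal to a constant $c_0$ on $[0,\frac18]$ and to $-\log r$ on $[\frac14,1]$. Let $\zeta(r)$ be a cutoff function equal to $1$ on $[0,\frac14]$ and to $0$ on $[\frac12,1]$. Put
$$\varphi_0(ry)=c(r)-\mu\,\zeta(r)\,h(ry).$$
For small $\mu>0$ we have $\bdry_r\varphi_0<0$ on $\{r\geq\frac14\}$.

At a critical point with $0<r<\frac14$ we have $du(y)=0$, so $u(y)\neq0$, and also
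$$c'(r)=2\mu r^{-3}e^{-1/r^2}u(y).$$
Since $c'\leq0$, this forces $u(y)<0$ and $c'(r)<0$. So the nonzero critical points form a compact subset of the invariant open set
$$\mathcal O=\{ry~|~\tfrac18<r<\tfrac14,\ u(y)<0\}.$$
All points of $\mathcal O$ have stabilizers in $\F$, by (D1) for $D'$.

Let $\xi$ be an invariant cutoff function that is supported in $\mathcal O$ and equals $1$ near this compact set. Invariant Morse functions are dense among invariant functions \cite{Wa}. If $\varphi_1$ is one that is sufficiently $C^1$-close to $\varphi_0$, then $\varphi=\varphi_0+\xi(\varphi_1-\varphi_0)$ has the required properties.
\end{proof}

\subsection{The immersed Lagrangian}\label{subsec: immersed}

We first define a family of embeddings $Y_b:M\to W$, $b\in B$, whose image is the unit sphere near the nonzero critical points of $\varphi$. Choose round balls of equal small radius around these critical points, disjoint from each other and contained in $\{\frac18<|b|<\frac14\}$. In each orbit choose one critical point, with stabilizer $H\in\F$. On the ball around it choose an $H$-invariant bump function $\rho$ with values in $[0,1]$, equal to $1$ near the center and to $0$ near the boundary. For $b$ in this ball and $g\in G$ put
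$$Y_{gb}(gm)=g\,\psi^H_{\rho(b)}(m).$$
This is well defined because $\psi^H_t$ is $H$-equivariant. Outside the balls put $Y_b(m)=m$. Extend the functions $\rho$ to an invariant function on $B$ that vanishes outside the balls.

Let $C$ be the constant of Lemma~\ref{lemma: rescale} for the family $j_Y$. The closure $A$ of $\{0<\rho<1\}$ contains no critical point of $\varphi$. So we can choose $T\geq1$ with $T|d\varphi|>C$ on $A$. Let $\kappa$ be a smooth nonincreasing function equal to $T$ on $[0,\frac12]$ and to $1$ on $[\frac34,1]$, and put
$$f(b)=\kappa(|b|)\,\varphi(b).$$
On $\{\frac12\leq|b|\leq1\}$ the function $f=-\kappa(r)\log r$ has negative radial derivative. Thus $f$ and $\varphi$ have the same critical points.

For $|b|\geq\frac34$ we have $e^{f(b)}Y_b(M)=|b|^{-1}M$. By (C), the trace of $e^fj_Y$ over $Q_1$ and the cap of $D$ over $Q_2$ fit together to form a closed, embedded, $G$-invariant Legendrian $\Lambda_0\subset J^1Q$.

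\begin{lemma}\label{lemma: only origin}
The double points of the projection $\Lambda_0\to T^*Q$ are the pairs $(0,m),(0,m')\in B\times M$ for which $(m,m')$ is a chord of $M$.
\end{lemma}

\begin{proof}
There are no double points over $Q_2$. Over $b\in A$ there are none by Lemma~\ref{lemma: rescale}(2). Near any $b\notin A$ the function $\rho$ is identically $1$ or identically $0$. In the first case $Y_b(M)$ is the unit sphere and Lemma~\ref{lemma: rescale}(1) applies. In the second case $Y$ is locally constant and $df(b)\neq0$ unless $b=0$, so Lemma~\ref{lemma: rescale}(3) applies for $b\neq0$. At $b=0$, Equation~\eqref{eqn: double} holds for every chord.
\end{proof}

\subsection{Removal of the double points}

\begin{thm}\label{thm: construction}
There is a $G$-invariant Legendrian $\Lambda\subset J^1Q$, $G$-equivariantly Legendrian isotopic to $\Lambda_0$, whose projection to $T^*Q$ is an embedding. Its image $L$ is an invariant nearby Lagrangian with $\F(L)=\F$.
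\end{thm}

\begin{proof}
\mbox{}

\step{1} We sort the double points. The endpoints of the chords of $M$ form a finite set. Partition it into subsets $M_1,\dots,M_l$ according to the value of $(\nu(m),\,m-\langle m,\nu(m)\rangle\nu(m))\in T^*\Sigma$. The two endpoints of a chord lie in the same subset, and $G$ permutes the subsets.

Let $H_i$ be the group of elements that preserve $M_i$. It fixes the corresponding point $(v,p)\in T^*\Sigma$. It therefore fixes every point of $M_i$, because each has the form $p+zv$. By (D1) we have $H_i\in\F$.

Choose smooth functions $\xi_i:M\to[0,1]$ with disjoint supports such that $\xi_i=1$ near $M_i$ and $\xi_{gi}(gm)=\xi_i(m)$ for all $g\in G$.

\step{2} We perturb the family. On $B'=\{|b|\leq\frac18\}$ we have $Y_b(m)=m$ and $f=T(c_0-\mu h)$. For one index $i$ in each $G$-orbit, and for small $\varepsilon\in(0,\frac18)$, use Lemma~\ref{lemma: removable} to define
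$$f_{i,\varepsilon}=T(c_0-\mu h^{H_i}_\varepsilon):B'\to\R.$$
For the other indices put $f_{gi,\varepsilon}(gb)=f_{i,\varepsilon}(b)$, which is consistent because $f_{i,\varepsilon}$ is $H_i$-invariant. No $f_{i,\varepsilon}$ has a critical point. On $B'\times M$ define
$$F_\varepsilon(b,m)=f(b)+\sum_{i=1}^l\xi_i(m)\big(f_{i,\varepsilon}(b)-f(b)\big),\qquad X_{\varepsilon,b}(m)=e^{F_\varepsilon(b,m)}\,m.$$
The function $F_\varepsilon$ is $G$-invariant, equals $f$ for $|b|\geq\varepsilon$, and converges to $f$ in $C^\infty$ as $\varepsilon\to0$. So for small $\varepsilon$ the maps $X_{\varepsilon,b}$ form an equivariant family of embeddings.

Let $\Lambda_\varepsilon$ be obtained from $\Lambda_0$ by replacing its part over $B'\times\Sigma$ with the trace of $j_{X_\varepsilon}$. It is a closed embedded invariant Legendrian. Linear interpolation between $f$ and $F_\varepsilon$ gives an equivariant Legendrian isotopy from $\Lambda_0$ to $\Lambda_\varepsilon$.

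\step{3} We claim that $\Lambda_\varepsilon\to T^*Q$ has no double points when $\varepsilon$ is small. Suppose instead that there are $\varepsilon_n\to0$ and double points of $\Lambda_{\varepsilon_n}$. By Lemma~\ref{lemma: only origin} these have the form $(b_n,m_n),(b_n,m_n')$ with $|b_n|\leq\varepsilon_n$. After passing to a subsequence, we may assume that $m_n\to m$ and $m_n'\to m'$.

The Lagrangian projections of the $\Lambda_{\varepsilon_n}$ converge in $C^1$ to that of $\Lambda_0$, which is an immersion. They are therefore injective on a fixed neighborhood of $(0,m)$ for large $n$, and so $m\neq m'$. Hence $(0,m),(0,m')$ is a double point of $\Lambda_0$, and $m$ and $m'$ belong to the same subset $M_i$.

For large $n$ we then have $\xi_i=1$ near both $m_n$ and $m_n'$. So near both $(b_n,m_n)$ and $(b_n,m'_n)$, the Legendrian $\Lambda_{\varepsilon_n}$ coincides with the trace of the constant family $M$ multiplied by $e^{f_{i,\varepsilon_n}}$. Since $df_{i,\varepsilon_n}(b_n)\neq0$, this trace has no double point over $b_n$ by Lemma~\ref{lemma: rescale}(3). This contradiction proves the claim.

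\step{4} Fix such an $\varepsilon$ and put $\Lambda=\Lambda_\varepsilon$. Its projection $L$ is an injectively immersed closed exact Lagrangian, and so it is an invariant nearby Lagrangian.

The part of $L$ over $Q_1$ is equivariantly parametrized by $B\times M$, which maps to $M\subset D$. The part over $Q_2$ maps equivariantly to $D$ by the coordinate $p$ of $\op{Cap}(D)$. By (D1), all stabilizers of $L$ belong to $\F$. Conversely, for $H\in\F$ property (D2) gives $M^H\cong\Sigma^H\neq\varnothing$, so $(B\times M)^H\neq\varnothing$. Hence $\F(L)=\F$.
\end{proof}

\begin{rmk}[Order of the choices]
The balls $D$, $D'$ and their isotopies are chosen first, then $\varphi$, then the family $Y$, then the constant $T$, then the functions $\xi_i$, and finally $\varepsilon$.
\end{rmk}

\section{Equivariant isotopies}\label{sec: isotopies}

\subsection{Legendrian isotopy}

\begin{prop}\label{prop: legendrian}
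For every $H\in\F$, the Legendrian $\Lambda$ of Theorem~\ref{thm: construction} is $H$-equivariantly Legendrian isotopic to the zero section of $J^1Q$.
\end{prop}

\begin{proof}
We start from $\Lambda_0$. Replacing $\rho$ by $t\rho$, with $t$ decreasing from $1$ to $0$, deforms $Y$ to the constant family. The Legendrian is now the union of the trace of $b\mapsto e^{f(b)}\bdry D$ and the cap of $D$. Next replace $D$ by $\psi^H_t(D)$ in both pieces. They continue to match by (C), so we may assume that $D$ is the unit ball.

Over $Q_1$ the Legendrian is then the $1$-jet of the function $e^{f(b)}$. Extend the curve of Section~\ref{subsec: cap} by $(r,s)=(0,\sigma)$ for $\sigma\in[-1,-\delta]$. Then
$$\op{Cap}(D)=\{(r(\sigma)v,\,(1+s(\sigma))v)~|~v\in\Sigma,\ \sigma\geq-1\}.$$
Choose a function $\tilde r$ with $\tilde r'>0$ that is a multiple of $1+\sigma$ near $\sigma=-1$ and equals $r$ wherever $r\geq1$. Replacing $r$ by $(1-t)r+t\tilde r$ gives an isotopy of embedded invariant exact Lagrangians in $T^*W$. They are linear near the origin and unchanged over $\{|q|\geq1\}$, and for $t=1$ we obtain a graph over $W$. Lift them to Legendrians that are also unchanged over $\{|q|\geq1\}$.

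We have now reached the $1$-jet of an invariant function on $Q$, and we scale this function to zero.
\end{proof}

\subsection{Hamiltonian isotopy}

Multiplication by a circle converts Legendrian isotopies into Hamiltonian ones.

\begin{prop}\label{prop: circle}
Let $j_t:M\to J^1Z$, $t\in[0,1]$, be an $H$-equivariant isotopy of closed Legendrians. Suppose that $j_0$ and $j_1$ have no chords, and let $L_0,L_1\subset T^*Z$ be their projections. Then $L_0\times S^1$ and $L_1\times S^1$ are $H$-Hamiltonian isotopic in $T^*(Z\times S^1)$.
\end{prop}

\begin{proof}
Given smooth functions $a:S^1\to[0,1]$ and $f:S^1\to\R$, let $L(a,f)$ be the Lagrangian projection of the trace of the family $\vartheta\mapsto e^{f(\vartheta)}j_{a(\vartheta)}$. It is an $H$-invariant immersed exact Lagrangian. We have $L(0,0)=L_0\times S^1$ and $L(1,0)=L_1\times S^1$.

Choose disjoint closed arcs $A_0,A_1\subset S^1$, and a function $a$ that equals $0$ on $A_0$ and $1$ on $A_1$. Let $C$ be a constant as in Lemma~\ref{lemma: rescale} that works for all the families defined by the functions $sa$ and $(1-s)a+s$, $s\in[0,1]$. For $i=0,1$ choose $f_i:S^1\to\R$ with $f_i'>C$ outside $A_i$. Join the following pairs by line segments:
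$$(0,0)\to(0,f_0)\to(a,f_0)\to(a,f_1)\to(1,f_1)\to(1,0).$$
For every pair on this path and every $\vartheta\in S^1$, either the first function takes the value $0$ or $1$ at $\vartheta$, or the derivative of the second exceeds $C$ at $\vartheta$. By Lemma~\ref{lemma: rescale}, all the corresponding Lagrangians are embedded.

This gives an equivariant isotopy of closed embedded exact Lagrangians. Its flux form is exact at each time. Extend a primitive to a compactly supported time-dependent function on $T^*(Z\times S^1)$ and average over $H$. The resulting Hamiltonian generates the isotopy.
\end{proof}

\subsection{Proofs of the main results}

\begin{proof}[Proof of Theorem~\ref{thm: classification}(2) and (3)]
There are finitely many separating families. Choose $k$ so that, for each of them, $\R[G]^k$ contains $W_*\oplus W_*\oplus\R$. Any $V\supset\R[G]^k$ can then be written as $(W'\oplus\R)\oplus W$ with $W$ and $W'$ containing $W_*$. Theorem~\ref{thm: construction} gives (2). Proposition~\ref{prop: legendrian} shows that $L$ is $H$-diffeomorphic to $S(V)$ for $H\in\F$. Together with Proposition~\ref{prop: circle} it gives (3).
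\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm: main}]
The implication (1)$\Rightarrow$(2) is Corollary~\ref{cor: solvable}. The implication (2)$\Rightarrow$(3) holds because $S(V)^G\neq\varnothing$. If $G$ is not solvable, apply Theorem~\ref{thm: classification}(2) to the family of solvable subgroups and a representation $V$ with $\dim V^G\geq2$. The resulting Lagrangian has no fixed point, so (3) fails.
\end{proof}

Corollary~\ref{cor: perfect} is Theorem~\ref{thm: classification}(3) for the family of proper subgroups. The examples can also be placed in closed symplectic manifolds.

\begin{cor}\label{cor: closed}
Let $V$ and $\F$ be as in Theorem~\ref{thm: classification}(2). Suppose that $G$ acts symplectically on a symplectic manifold and preserves a Lagrangian $L_0$ that is $G$-diffeomorphic to $S(V)\times S^1$. Then every neighborhood of $L_0$ contains an invariant Lagrangian which is $H$-Hamiltonian isotopic to $L_0$ for all $H\in\F$ and has no point fixed by any $K\notin\F$.
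\end{cor}

\begin{proof}
Fiberwise dilation of $T^*(S(V)\times S^1)$ is equivariant and conformally symplectic. It moves $L\times S^1$, together with the supports of the finitely many isotopies, into any given equivariant Weinstein neighborhood of $L_0$.
\end{proof}

For instance, $L_0$ can be the real locus of the monotone product of $\mathbb{CP}^1$ with the projective quadric whose real points are $S(V)$.

\begin{rmk}
We have not tried to minimize $k(G)$. We also do not decide whether the sphere $L$ is Hamiltonian isotopic to the zero section in $T^*S(V)$ itself, before multiplication by the circle.
\end{rmk}

\end{document}
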